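# Spatially Coupled LDPC Codes Achieve the Holevo Capacity with Local Quantum Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** In *classical-quantum channel coding*, each transmitted symbol reaches the receiver as a quantum state. The best achievable rate is the Holevo capacity, and attaining it generally requires joint measurements on many outputs. We ask whether low-density parity-check (LDPC) codes can attain it when each bit is decoded from a small neighborhood in the Tanner graph. We show that *spatially coupled* regular LDPC codes do so on every symmetric binary-input channel, with pure or mixed outputs of any finite dimension. A single code with degrees $O(\log(1/\epsilon))$ works for all such channels whose capacity exceeds its design rate by $\epsilon$. For fixed $\epsilon$, the decoder has $O(n\log^3 n)$ gates, polylogarithmic depth and vanishing block error probability. For fixed degrees, we give a variational formula for the Holevo information of the coupled code, and prove that local decoding has the same threshold as the optimal measurement in the limit of wide coupling. The results extend to arbitrary finite input alphabets, to compression with quantum side information, and to state merging.

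## 1 Introduction

Suppose that a sender encodes a message into classical symbols, and that the channel turns each symbol into a quantum state. Weak optical signals are the standard example. A receiver who measures the outputs one at a time faces a classical decoding problem, but may lose most of the available rate. Reaching the capacity [2] calls for a code whose structure makes a good *joint* measurement feasible.

For classical channels, one such structure is a sparse graph. Kudekar, Richardson and Urbanke [3] proved that spatially coupled LDPC codes achieve capacity universally under belief propagation. In this paper, we prove the corresponding theorem for channels with quantum outputs.

### 1.1 Problem Setup

**Channels and codes.** A binary-input classical-quantum channel is a pair of density matrices $c=(c_0,c_1)$. It is *symmetric* if some unitary $V$ satisfies $Vc_0V^\dagger=c_1$ and $Vc_1V^\dagger=c_0$. Outside Section 4, "channel" means a symmetric binary-input channel. The sender picks $X^n$ from a linear code $\mathcal C\subseteq\mathbb F_2^n$, and the receiver gets systems $B^n$ in the state $c_{X_1}\otimes\dots\otimes c_{X_n}$.

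**Information-theoretic limits.** Let $H(c)=H(X|B)$ be the conditional von Neumann entropy of a uniform input bit. The capacity is $\chi(c)=1-H(c)$ [2]. For two pure states whose overlap tends to one, the ratio of $\chi(c)$ to the capacity after symbol-wise measurement is unbounded.

**Efficient algorithms.** Polar codes achieve $\chi(c)$ [6], but that construction does not supply an efficient decoder for general channels [7]. For *pure* outputs, Renes [8] introduced belief propagation with quantum messages (BPQM), which gives a decoder for polar codes. BPQM is optimal on tree codes [9, 10], and numerical thresholds close to capacity have been reported for turbo codes [11]. For *mixed* outputs, Brandsen, Mandal and Pfister [12] proposed a paired-measurement version and computed its LDPC thresholds. That version is suboptimal in general.

Concatenation [13] gives polynomial-time decoding at any fixed gap to capacity, by measuring short random inner codes exhaustively. It says nothing about the standard LDPC ensembles, their optimal thresholds, or the power of decoding along their graphs. These are the questions settled here for coupled ensembles. We do not improve on concatenation in how the constants depend on the gap.

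### 1.2 Spatial Coupling and Potential Functions

A spatially coupled design places copies of a system along a line and connects nearby copies [14]. A few known positions start a wave of successful decoding.

Our starting point is the approach of Tan, Pascual Cobo and Venkataramanan [1] to quantitative group testing and pooled data. They use a band-diagonal random design and describe the algorithm by a monotone coupled recursion. The potential function method of Yedla et al. [5] then bounds the limit of this recursion by a *global minimizer* of the uncoupled potential, whereas the uncoupled algorithm stops at its worst stationary point. A rough estimate of the potential is enough to conclude.

We follow the same three steps, but the state of our recursion is a pair of non-commuting matrices whose dimension grows at each iteration. The scalar theorem of [5] therefore does not apply. Nor do the proofs for classical channels [3, 4], which use compactness and other properties of distributions of log-likelihood ratios. There is also an algorithmic obstacle: quantum messages cannot be copied, and decoding one bit disturbs the outputs needed for the next.

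### 1.3 Main Contributions

Section 3 describes the code and the decoder. Theorem 1 shows that if the coupled recursion reaches a small constant error probability, then a circuit of near-linear size recovers the whole codeword.

Theorem 2 determines the conditional entropy of the coupled code for every channel and all degrees $3\le d_v<d_c$. It also shows that our decoder and the optimal measurement have the same limiting threshold along every degraded family of channels.

Theorem 3 shows that the gap between this threshold and capacity is exponentially small in the degrees, uniformly over channels. This order of sparsity is optimal already for classical channels [19]. Section 4 treats general alphabets and state merging.

We know of no earlier proof that regular LDPC ensembles, coupled or not, approach the Holevo capacity of general channels under local decoding. We also know of no earlier formula for their Holevo information.

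**Key technical ideas.** We show that the potential function method needs only the chain rule and one order inequality, which for quantum channels follows from strong subadditivity (Lemma 1). Taylor expansions are replaced by one-sided Riemann sums along a chain of degraded channels (Lemma 5). This removes any need for a metric, a limiting channel or a bound on dimension. We also allow any admissible sequence of channels as the boundary condition. This identifies the global minimum of the potential even though channels are only partially ordered.

### 1.4 Other Related Work

**Classical threshold saturation.** Our potential is that of Kumar et al. [4], evaluated with von Neumann entropy. The one-sided comparison system comes from [4, 5], and summation along a monotone profile is related to the spatial integration of [15]. Combining coupling with an area theorem [18] to obtain an entropy formula follows [16, 17]. Kasai [20] recently achieved classical capacity at fixed degrees using punctured variables.

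**Quantum ingredients.** The channel operations in Section 2 and their entropy identity appear in [6, 21]. Measuring a bit and then undoing the computation is standard in BPQM [8, 10]. Our bound for the min-sum stage uses the Laplace transform argument of [26].

## 2 Preliminaries

**Notation.** Logarithms have base 2, and $h_2$ is the binary entropy function. Hilbert spaces are finite-dimensional. Circuits use ancillas and arbitrary two-qubit gates, and may depend on the code and the channel. In estimates as $n\to\infty$, constants may depend on all parameters other than $n$.

**Operations on channels.** For channels $a,b$, define
$$(a\circledast b)_x=a_x\otimes b_x,\qquad (a\boxplus b)_x=\tfrac12\sum_{u\in\mathbb F_2}a_{x+u}\otimes b_u .$$
The *mixture* $sa+(1-s)b$ has outputs $sa_x\oplus(1-s)b_x$, so the receiver learns which channel was used. All three operations preserve symmetry.

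Write $a\preceq b$, and say that $b$ is noisier, if one completely positive trace-preserving map sends $a_x$ to $b_x$ for both $x$. We identify $a$ and $b$ when $a\preceq b\preceq a$. The three operations are monotone in this order. Both products are commutative and associative, and distribute over mixtures.

Let $\mathsf P$ be the perfect channel and $\mathsf N$ the useless one. Then $\mathsf P\preceq a\preceq\mathsf N$, $a\circledast\mathsf P=\mathsf P$, and $a\circledast\mathsf N=a\boxplus\mathsf P=a$.

The entropy $H$ is affine under mixtures and nondecreasing in $\preceq$. We set
$$\langle a,b\rangle=H(a\circledast b),$$
and extend this pairing bilinearly to formal linear combinations.

**Lemma 1.** *Let $a\preceq a'$ and $b\preceq b'$. Then:*

1. $H(a\circledast b)+H(a\boxplus b)=H(a)+H(b)$.
2. $0\le\langle a'-a,b'-b\rangle\le H(a')-H(a)$.
3. $0\le H(a'*b)-H(a*b)\le H(a')-H(a)$ *for* $*\in\{\circledast,\boxplus\}$.

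The proof is in Appendix A.

**Distinguishability.** Let $\delta(a)=\frac12\|a_0-a_1\|_1$ and $\operatorname{Fid}(a)=\|\sqrt{a_0}\sqrt{a_1}\|_1$. The minimum error probability is $P_e(a)=(1-\delta(a))/2$. It is attained by the *Helstrom measurement*, which measures the sign of $a_0-a_1$ and tosses a fair coin on its kernel. Like $H$, the functional $P_e$ is affine and nondecreasing. We use the standard bounds
$$1-H(a)\le2\delta(a),\qquad H(a)\le h_2(P_e(a)),\qquad P_e(a)\le\operatorname{Fid}(a)\le\sqrt{1-\delta(a)^2}.\tag{1}$$
The first follows from $H(a)\ge H_{\min}(X|B)=-\log(1-P_e(a))$ [23]. The second is Fano's inequality, and the third is from [24]. Directly from the definitions,
$$\delta(a\boxplus b)=\delta(a)\delta(b),\qquad\operatorname{Fid}(a\circledast b)=\operatorname{Fid}(a)\operatorname{Fid}(b).\tag{2}$$

**Quantum union bound [25].** If binary projective measurements $\{\Pi_j,I-\Pi_j\}$ are applied in sequence to a state $\rho$, then
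$$\mathbb P[\text{some outcome is not }\Pi_j]\le4\sum_j\operatorname{tr}\rho(I-\Pi_j).\tag{3}$$

## 3 Spatially Coupled Design for Symmetric Channels

Fix degrees $3\le d_v<d_c$, a coupling width $\omega\ge1$ and a length $\Lambda>\omega$. Put $R=1-d_v/d_c$ and $L=\Lambda-\omega$. The block length is $n=M\Lambda$, where $M\to\infty$ through multiples of $\omega d_c$.

**Definition 1.** Each position in $\mathbb Z_\Lambda$ holds $M$ variables with $d_v$ sockets each, and $Md_v/d_c$ checks with $d_c$ sockets each. The *coupled graph* is a uniformly random matching of variable sockets to check sockets, subject to having exactly $Md_v/\omega$ edges from variable position $i$ to check position $i+j$, for every $i$ and $0\le j<\omega$. Variables at positions $L+1,\dots,\Lambda$ are called *seeds*.

Set aside one socket of each variable $v$. The depth-$t$ *computation tree* of $v$ consists of the non-backtracking walks of length at most $2t$ that leave through its other sockets. Nodes are labeled by their positions. The tree is *proper* if no node of the graph occurs in it twice.

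Let $J$ be the least integer with $(d_v-1)^J\ge4\log n$. Let $\mathcal E$ be the set of variables whose depth-$2J$ tree is not proper. The code $\mathcal C$ consists of the words that satisfy all checks and vanish on the seeds and on $\mathcal E$. Its rate is at least
$$R-\omega/\Lambda-|\mathcal E|/n.\tag{4}$$

### 3.1 The Local Decoder

For a labeled tree $\mathcal T$, a *tree codeword* is an assignment to its variables that satisfies its checks. The *tree channel* $a_{\mathcal T}$ takes a bit, draws a uniform tree codeword with that bit at the root, and sends the seeds through $\mathsf P$ and all other variables through $c$.

Fix an integer $T$, and let $n$ be large enough that $T\le J$. For each non-seed $v\notin\mathcal E$, the decoder takes the depth-$(J+T)$ tree of $v$, supplies $|0\rangle$ for each seed, and proceeds as follows.

1. **Quantum stage.** The variables at depth $J$ are the roots of disjoint depth-$T$ subtrees. On each subtree, compute the Helstrom measurement of its tree channel. Record the outcome $\hat x$ as the message $(-1)^{\hat x}$.
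2. **Min-sum stage.** Pass integer messages toward $v$. A check sends the product of the incoming signs times the smallest incoming magnitude. A variable sends the sum of its incoming messages. The decision is 0 if the message at $v$ is positive, and 1 otherwise.
3. **Rewinding.** Carry out both stages unitarily, using fresh ancillas. Measure only the decision, and then apply the inverse unitary.

For each $v$, this is a binary projective measurement on the outputs and its own ancillas. Let $\varepsilon_v$ be its error probability on undisturbed outputs, maximized over tree codewords.

**Density evolution.** Define
$$g(a)=a^{\boxplus(d_c-1)},\qquad f(a)=c\circledast a^{\circledast(d_v-1)},\qquad S_c(a)=f(g(a)).$$
Set $x_i^t=\mathsf P$ for $i\notin[1,L]$. For $i\in[1,L]$, set $x_i^0=c$ and
$$w_i^t=\frac1\omega\sum_{j=0}^{\omega-1}g\Big(\frac1\omega\sum_{k=0}^{\omega-1}x^t_{i+j-k}\Big),\qquad x_i^{t+1}=f(w_i^t).\tag{5}$$
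Because there are $\omega$ seed positions, the recursion is the same on $\mathbb Z_\Lambda$ as on $\mathbb Z$. Our decoding condition is
$$\max_iP_e(x_i^T)\le p_*:=\frac1{64d_c^4}.\tag{6}$$

**Theorem 1 (From density evolution to block decoding).** *Fix $d_v,d_c,\omega,\Lambda,T$. With probability $1-o(1)$ over the graph, $|\mathcal E|\le\sqrt n$ and*
$$4\sum_v\varepsilon_v\le1/n\tag{7}$$
*holds simultaneously for all channels satisfying (6). On each such channel, every codeword is decoded correctly with probability at least $1-1/n$. The decoder has $O(n\log^\kappa n)$ gates and depth $O(\log^{3\kappa}n)$, where $\kappa=1+\frac{\log(d_c-1)}{\log(d_v-1)}$.*

The theorem is proved in Section 5.

### 3.2 Threshold Saturation and Capacity

Fixed points of $S_c$ need not be finite-dimensional, so we work with monotone sequences instead.

**Definition 2.** The *potential function* is
$$U(a;c)=H(g(a))-\Big(1-\frac1{d_c}\Big)H(a^{\boxplus d_c})-\frac1{d_v}H\big(c\circledast g(a)^{\circledast d_v}\big).\tag{8}$$
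A sequence $y=(y^t)_{t\ge0}$ of channels is *$c$-admissible* if $y^{t+1}\preceq y^t$ and $y^{t+1}\preceq S_c(y^t)$ for all $t$. Each entropy in (8) is monotone along such a sequence, so $U(y;c)=\lim_tU(y^t;c)$ exists. Define
$$\Phi(c)=-d_v\inf\{U(y;c):y\text{ is }c\text{-admissible}\}.$$

The constant sequence $\mathsf P$ is admissible and has potential zero. Hence $\Phi(c)\ge0$.

**Theorem 2 (Entropy formula and threshold saturation).** *Let $c$ be any channel.*

1. *For $X^n$ uniform on $\mathcal C$, with the expectation taken over the graph,*
$$\limsup_{n\to\infty}\Big|\frac1n\mathbb E\,H(X^n|B^n)-\Phi(c)\Big|\le2\sqrt{\frac{d_v}\omega}+\frac\omega\Lambda .$$
2. *Suppose that $\Phi(c')=0$ for some $c'\succeq c$ with $H(c')>H(c)$. Then for all sufficiently large $\omega$ and every $\Lambda>\omega$, condition (6) holds for some $T$.*
3. *Suppose that $\Phi(c)>0$. Then for all sufficiently large $\omega$ and $\Lambda/\omega$, the ensemble-average bit error probability of every decoder stays bounded away from zero.*

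Consider any family $(c_\theta)$ that becomes noisier as $\theta$ grows, with strictly increasing entropy. The function $\Phi(c_\theta)$ is nondecreasing (Lemma 6). Below $\theta^*=\sup\{\theta:\Phi(c_\theta)=0\}$ the local decoder succeeds, and above $\theta^*$ no measurement does. The next lemma locates this threshold for large degrees.

**Lemma 2.** *For every $\alpha_0\in(0,1)$ there is $C=C(\alpha_0)$ with the following property. Let $\epsilon\in(0,1)$, $d_v/d_c\ge\alpha_0$, $d_c\ge C\log(2/\epsilon)$ and $\chi(c)\ge R+\epsilon$. Then every channel $a$ with $P_e(S_c(a))>p_*$ satisfies*
$$\max\{U(a;c),\,U(S_c(a);c)\}\ge\frac\epsilon{2d_c}.$$

The proof is in Appendix B. We enlarge $C$ so that $d_c-1\le(d_v-1)^2$, which gives $\kappa\le3$.

**Theorem 3 (Universal achievement of capacity).** *Let $d_v/d_c\ge\alpha_0$ and $d_c\ge C(\alpha_0)\log(2/\epsilon)$, and take*
$$\omega=\lceil4d_c/\epsilon\rceil,\qquad\Lambda=\lceil\omega/\epsilon\rceil,\qquad T=2\Lambda+\omega d_vd_c+1 .$$
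*Then (6) holds for every channel with $\chi(c)\ge R+\epsilon$. Consequently, with probability $1-o(1)$, the code has rate at least $R-\epsilon-o(1)$ and is decodable on all these channels, with block error probability at most $1/n$ and $O(n\log^3n)$ gates.*

Theorems 2 and 3 are proved in Section 6.

Coupling is essential here. Trace distance is subadditive under tensor products, so $\delta(S_c(a))\le\delta(c)+d_v\delta(a)^{d_c-1}$. Suppose that $\delta(c)\le1-2\eta$ with $\eta>0$, and that the degrees are large enough that $d_v(1-\eta)^{d_c-1}\le\eta$. Then every iterate of the uncoupled recursion has $\delta\le1-\eta$, so its error probability never falls below $\eta/2$.

## 4 General Channels and State Merging

In this section, $n$ runs through the large multiples of a fixed integer. We begin with compression with quantum side information, whose optimal rate is $H(X|B)$ [27].

**Proposition 1.** *Let $\sum_{x\in\mathbb F_2}p(x)|x\rangle\langle x|\otimes\rho_x$ be any state on $XB$, and let $\epsilon>0$. There are binary matrices $\mathbf H$ with at most $n(H(X|B)+\epsilon)$ rows, and with row and column weights bounded independently of $n$, such that $X^n$ can be recovered from $\mathbf HX^n$ and $B^n$. The error probability is at most $1/n$, and the decoder has $O(n\log^3n)$ gates.*

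*Proof.* If $H(X|B)+\epsilon\ge1$, take the identity matrix. Otherwise, let $c$ map a bit $\sigma$ to $(X+\sigma,B)$. This channel is symmetric, and $H(c)=H(X|B)$. Apply Theorem 3 with gap $\epsilon/4$ and $d_v/d_c-H(c)\in[\epsilon/4,\epsilon/2]$. Let $\mathbf H$ consist of the checks, together with a row of weight one for each seed and each variable in $\mathcal E$.

To decode $X_v$, the receiver draws a fresh assignment $\beta$ on the tree of $v$, uniformly among those whose checks agree with the syndrome. This is done from the root down, in time linear in the size of the tree. Then $\sigma=\beta+X$ is a uniform tree codeword, independent of $(X^n,B^n)$. Given $\sigma$, the pairs $(\beta_j,B_j)$ are independent outputs of $c$ on the inputs $\sigma_j$. At seeds, the receiver knows $\sigma_j$.

The local measurement therefore finds $\sigma_v$, and hence $X_v$, with error probability at most $\varepsilon_v$. Apply (3) conditionally on $X^n$ and the sampled assignments, average, and use (7). ∎

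**Theorem 4.** *Consider any classical-quantum channel with a finite input alphabet. Every rate below its Holevo capacity is achieved by a fixed number of cosets of the codes in Proposition 1, followed by a symbol-wise map. The average block error probability is $O(1/n)$, and the decoder has $O(n\log^3n)$ gates.*

*Proof.* We use multilevel coding with Gallager's mapping [30]. By continuity, there are $m$ and a map $\phi$ from $m$ uniform bits $Y_1,\dots,Y_m$ to the input alphabet such that $I(Y_1\cdots Y_m;B)$ exceeds the given rate.

Apply Proposition 1 to each $Y_j$ with side information $(B,Y_{<j})$, and decode the levels in order. To bound the error, condition on all inputs and apply (3) once, to all the measurements that would be made if the earlier levels were correct. The average error probability is at most $m/n$.

Some values of the $m$ syndromes therefore have conditional error probability at most $m/n$. Fix them. The product of the corresponding cosets has rate at least
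$$m-\sum_jH(Y_j|BY_{<j})-m\epsilon=I(Y_1\cdots Y_m;B)-m\epsilon ,$$
which exceeds the given rate for small $\epsilon$. ∎

In *state merging*, Alice and Bob hold the parts $A$ and $B$ of many copies of a pure state $\psi_{ABE}$, and Alice's part must be transferred to Bob. The optimal net entanglement cost is $H(A|B)$ per copy [28].

**Theorem 5.** *Let $A$ be a qubit and let $\epsilon>0$. There is a one-way protocol that merges $\psi^{\otimes n}$ with error $O(n^{-1/2})$ in trace distance. It consumes at most $n(1+H(A|B)+2\epsilon)$ ebits and returns $n$ ebits. Alice applies a Clifford circuit of depth independent of $n$, and Bob uses $O(n\log^3n)$ gates.*

*Proof.* We use the two-basis approach of Boileau and Renes [29]. Write $\psi^{\otimes n}=\sum_z|z\rangle_A|\psi_z\rangle_{BE}$. Let $\mathbf H_1$ be given by Proposition 1 for the outcome $Z$ of measuring $A$, with side information $B$.

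For each row $h$ of $\mathbf H_1$, Alice adds $h\cdot z$ to her half of an ebit, measures that half, and sends the result. After a bit flip, Bob holds $|h\cdot z\rangle$ coherently. He runs the decoder unitarily, copies its answer into a register $A'$, reverses the decoder, and uses $A'$ to erase the syndrome. The resulting vector has inner product with
$$\sum_z|z\rangle_A|z\rangle_{A'}|\psi_z\rangle_{BE}$$
equal to the probability of correct decoding. It is therefore within $\sqrt{2/n}$ of this state.

Alice now applies Hadamard gates, turning this state into $2^{-n/2}\sum_x|x\rangle_A\,\mathsf Z_{A'}^x\,\psi_{A'BE}^{\otimes n}$, where $\mathsf Z$ is the phase flip. The parties repeat the procedure for $x$, whose conditional entropy per copy given $A'B$ is $1+H(AB)-H(ZB)$. Bob uses his coherent copy of $x$ to undo $\mathsf Z^x$. This leaves $n$ ebits and $\psi_{A'BE}^{\otimes n}$.

The two conditional entropies add up to $1+H(A|B)$. Alice's depth is bounded because the row and column weights are bounded. ∎

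## 5 Proof of Theorem 1

**High-level sketch.** We first compare computation trees with an ideal random tree, whose average channel is given by (5). We then show that the min-sum stage reduces the error doubly exponentially. This makes each measurement reliable enough for the union bound (3).

### 5.1 Local Structure of the Graph

In the *ideal tree*, a variable at position $i$ has child checks at positions $i+j$, and a check at position $r$ has child variables at positions $r-j$. All offsets $j$ are independent and uniform on $\{0,\dots,\omega-1\}$.

A tree channel is built by applying $\boxplus$ at checks and $\circledast$ at variables. By distributivity, the mixture of $a_{\mathcal T}$ over ideal depth-$t$ trees rooted at $i$ is $x_i^t$.

**Lemma 3.** *Consider a computation tree with $s=o(\sqrt n)$ edges, where the root may use all its sockets. It fails to be proper with probability $O(s^2/n)$. The probability that it is proper and has a given labeling is at most $1+o(1)$ times the ideal probability, uniformly over labelings.*

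*Proof.* Let $Q=Md_v$, and expose the edges one at a time. The free sockets at a position are exchangeable. So the next socket is matched to a given adjacent position with probability at most $(Q/\omega)/(Q-s)$, and its partner is uniform among the free sockets there. It meets a visited node with probability at most $(s+1)d_c/(Q-s)$.

Summing the second bound over the edges proves the first claim. Multiplying the first bound proves the second, since $(1-s/Q)^{-s}=1+o(1)$. ∎

Trees of depth $2J$ have polylogarithmic size. Hence $\mathbb E|\mathcal E|$ is polylogarithmic, and $|\mathcal E|\le\sqrt n$ with probability $1-o(1)$.

### 5.2 The Error of One Measurement

For a tree codeword $\sigma$, let $V^\sigma$ apply the symmetry of each variable's channel wherever $\sigma_j=1$. It maps the output state of $\sigma'$ to that of $\sigma'+\sigma$. It therefore conjugates $(a_{\mathcal T})_0-(a_{\mathcal T})_1$ to $(-1)^{\sigma_{\rm root}}$ times itself. Consequently, the Helstrom measurement has the same error probability $P_e(a_{\mathcal T})$ on every tree codeword.

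Let $e(\mathcal T)$ be this probability rounded up to a multiple of $p_*$. Under (6), the function $e$ belongs to the set $\mathcal F$ of functions from labeled depth-$T$ trees to $p_*\mathbb Z\cap[0,1]$ whose ideal mean is at most $2p_*$ at every root position. The set $\mathcal F$ is finite, and depends on neither $n$ nor $c$.

Fix a proper tree of depth $J+T$ and a tree codeword. The output is a product state, so the Helstrom outcomes on disjoint subtrees are independent. Multiply each message by $(-1)^x$, where $x$ is the true value of the bit it estimates. These aligned messages obey the same update rules. A wrong decision requires the aligned message at the root to be nonpositive.

Put $\lambda=\sqrt{p_*}=1/(8d_c^2)$. Assign the value $Z=\lambda+e(\mathcal T)/\lambda$ to a variable at depth $J$ with subtree $\mathcal T$. For variables closer to the root, set
$$Z=\prod_{\text{child checks}}\ \sum_{\text{children of the check}}Z .$$

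We claim that each variable's aligned message $\mu$ satisfies $\mathbb E\lambda^\mu\le Z$. This is clear at depth $J$. At a check, the output is at least the smallest input, so $\lambda^{\mu_{\rm out}}\le\sum\lambda^{\mu_{\rm in}}$. At a variable, the inputs are independent and are added. The claim follows by induction. In particular, $\varepsilon_v\le Z_v(e)$, the value at the root.

Let $\bar Z_j$ be the ideal mean of $Z$ at depth $J-j$, maximized over positions. For $e\in\mathcal F$,
$$\bar Z_0\le3\lambda<\frac1{2d_c^2},\qquad\bar Z_{j+1}\le(d_c\bar Z_j)^{d_v-1}.$$
Since $d_v\ge3$, we have $d_c^2\bar Z_{j+1}\le(d_c^2\bar Z_j)^{d_v-1}$. Hence $\bar Z_J\le2^{-(d_v-1)^J}\le n^{-4}$.

### 5.3 All Bits and All Channels

By Lemma 3, the sum of $Z_v(e)$ over the decoded variables has expectation at most $2n^{-3}$. By Markov's inequality, with probability at least $1-8|\mathcal F|n^{-2}$ this sum is at most $1/(4n)$ for every $e\in\mathcal F$. This proves (7) for all channels satisfying (6). The block error bound follows from (3), with all ancillas included in the initial state.

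Each tree has size $s=O(\log^\kappa n)$. Each Helstrom measurement acts on a bounded number of outputs, and so takes $O(1)$ gates. Messages $j$ levels above the quantum stage have $O(j+1)$ bits, and their number decreases geometrically in $j$. One bit therefore costs $O(s)$ gates.

Each tree meets $O(s^2)$ others. A greedy coloring groups the measurements into $O(s^2)$ rounds, each acting on disjoint systems. The depth is thus $O(s^3)$. ∎

## 6 Proofs of Theorems 2 and 3

### 6.1 A Coupled Recursion with General Boundary Values

Write $U(a;c)=K(a)-F(g(a))$, where
$$K(a)=H(g(a))-\Big(1-\frac1{d_c}\Big)H(a^{\boxplus d_c}),\qquad F(a)=\frac1{d_v}H(c\circledast a^{\circledast d_v}).$$

**Lemma 4.** *If $a\preceq a'$, then*
$$F(a')-F(a)\ge\langle f(a),a'-a\rangle,\qquad K(a')-K(a)\le\langle a',g(a')-g(a)\rangle.\tag{9}$$
*If $b\preceq a$ and $b\preceq S_c(a)$, then*
$$U(S_c(a);c)\le U(b;c)+d_vd_c\big(H(a)-H(b)\big).\tag{10}$$

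*Proof.* Replacing one factor at a time gives
$$F(a')-F(a)=\frac1{d_v}\sum_{j=0}^{d_v-1}\big\langle c\circledast(a')^{\circledast j}\circledast a^{\circledast(d_v-1-j)},\,a'-a\big\rangle .$$
Each left argument is noisier than $f(a)$, so Lemma 1(2) gives the first inequality.

Next let $G(a)=H(a)-H(a^{\boxplus d_c})/d_c$. By Lemma 1(1), $K(a)=\langle a,g(a)\rangle-G(a)$ and
$$G(a')-G(a)=\frac1{d_c}\sum_{j=0}^{d_c-1}\big\langle(a')^{\boxplus j}\boxplus a^{\boxplus(d_c-1-j)},\,a'-a\big\rangle\ge\langle g(a),a'-a\rangle .$$
Substitution gives the second inequality.

For (10), apply (9) to $K$ at $b\preceq S_c(a)$ and to $F$ at $g(b)\preceq g(S_c(a))$:
$$U(S_c(a);c)-U(b;c)\le\big\langle S_c(a)-S_c(b),\,g(S_c(a))-g(b)\big\rangle\le H(S_c(a))-H(S_c(b)).$$
Lemma 1(3), applied to one factor at a time, bounds the last difference by $d_vd_c(H(a)-H(b))$. ∎

**Lemma 5.** *For every $c$-admissible sequence $y$, there is a $c$-admissible sequence $\zeta$ such that $x_i^t\preceq\zeta^t$ and $w_i^t\preceq g(\zeta^t)$ for all $t$ and all $i\in[1,L]$, and*
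$$U(\zeta^t;c)\le U(y^t;c)+\frac{1+D_t-D_{t+1}}\omega.\tag{11}$$
*Here $(D_t)$ is nonnegative and nonincreasing, and $D_0=\Lambda$ if $y\equiv\mathsf P$. In particular, $U(\zeta;c)\le U(y;c)+1/\omega$.*

*Proof.* Define a recursion on $\mathbb Z$. For $i\le0$, put $z_i^t=y^t$. For $i\ge1$, put $z_i^0=\mathsf N$ and $z_i^{t+1}=f(q^t_{\min(i,L)})$, where
$$u_r^t=\frac1\omega\sum_{j=0}^{\omega-1}z^t_{r-j},\qquad q_i^t=\frac1\omega\sum_{j=0}^{\omega-1}g(u^t_{i+j}).$$
Induction on $t$ shows that, for all $i\in\mathbb Z$,
$$z_i^t\preceq z_{i+1}^t,\qquad z_i^{t+1}\preceq z_i^t,\qquad z_i^{t+1}\preceq f(q_i^t),\qquad x_i^t\preceq z_i^t.\tag{12}$$
Away from the left boundary, these follow from monotonicity of the operations. At the boundary they follow from admissibility, since $y^{t+1}\preceq y^t$ and $y^{t+1}\preceq f(g(y^t))\preceq f(q_i^t)$ for every $i$.

Let $\zeta^t=z_L^t$, the noisiest channel in the profile. Then $q_i^t\preceq g(\zeta^t)$ for all $i$. So $\zeta$ is admissible and dominates (5) as claimed. Put $D_t=\sum_{i=1-\omega}^{\Lambda}H(z_i^t)$.

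Fix $t$ and omit it from $u$ and $q$. The channels $u_r$ increase from $y^t$ to $\zeta^t$. The channels $q_i$ increase from $q_{-\omega}=g(y^t)$ to $q_\Lambda=g(\zeta^t)$, and are constant outside this range. By (9) and a change of summation index,
$$K(\zeta^t)-K(y^t)\le\sum_r\langle u_r,g(u_r)-g(u_{r-1})\rangle=\sum_{i=1-\omega}^{\Lambda}\langle z_i^t,q_i-q_{i-1}\rangle .$$
By (9), (12) and Lemma 1(2),
$$F(g(\zeta^t))-F(g(y^t))\ge\sum_{i=1-\omega}^{\Lambda}\langle f(q_{i-1}),q_i-q_{i-1}\rangle\ge\sum_{i=1-\omega}^{\Lambda}\langle z_{i-1}^{t+1},q_i-q_{i-1}\rangle .$$

The coupling now supplies the small factor, because
$$q_i-q_{i-1}=\frac1\omega\big(g(u_{i+\omega-1})-g(u_{i-1})\big).$$
Since $z_{i-1}^{t+1}\preceq z_i^t$, subtracting the two bounds and applying Lemma 1(2) gives
$$U(\zeta^t;c)-U(y^t;c)\le\frac1\omega\sum_{i=1-\omega}^{\Lambda}\big(H(z_i^t)-H(z_{i-1}^{t+1})\big).$$
The sum equals $D_t-D_{t+1}+H(\zeta^{t+1})-H(y^{t+1})$, which proves (11). ∎

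**Lemma 6.** *The function $\Phi$ is nondecreasing, and $\Phi(\mathsf N)\le R$. If $c\preceq c'$ and $w_i^t$ is defined by (5) for $c$, then*
$$\limsup_{t\to\infty}\max_{i\in[1,L]}\big\langle c'-c,(w_i^t)^{\circledast d_v}\big\rangle\le\Phi(c')-\Phi(c)+\frac{d_v}\omega.\tag{13}$$

*Proof.* Any $c$-admissible sequence $\zeta$ is also $c'$-admissible, and
$$d_v\big(U(\zeta;c)-U(\zeta;c')\big)=\lim_t\big\langle c'-c,g(\zeta^t)^{\circledast d_v}\big\rangle\ge0 .$$
This proves monotonicity. Now take $\zeta$ from Lemma 5. By Lemma 1(2), the limit above is at least the left side of (13). It is also at most $d_vU(y;c)+d_v/\omega+\Phi(c')$. Taking the infimum over $y$ proves (13).

Finally, let $y$ be $\mathsf N$-admissible and write $b=g(y^t)$. For $1\le j<d_v$, we have $y^{t+1}\preceq b^{\circledast(d_v-1)}\preceq b^{\circledast j}$ and $g(y^{t+1})\preceq b$. By Lemma 1(1),
$$H(b^{\circledast(j+1)})-H(b^{\circledast j})=H(b)-H(b^{\circledast j}\boxplus b)\le H(b)-H\big((y^{t+1})^{\boxplus d_c}\big).$$
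Summing gives $H(b^{\circledast d_v})\le d_vH(b)-(d_v-1)H((y^{t+1})^{\boxplus d_c})$. Substituting in (8), we obtain
$$-d_vU(y;\mathsf N)\le R\lim_tH\big((y^t)^{\boxplus d_c}\big)\le R.\qquad∎$$

### 6.2 Proof of Parts 1 and 3 of Theorem 2

Let $h_n(c)=\frac1n\mathbb E\,H(X^n|B^n)$. Fix $a\preceq b$, and consider the mixtures $c^{(s)}=(1-s)a+sb$ for $s\in[0,1]$.

Each coordinate $X_v$ is either identically zero or uniform. In the second case, let $e_v$ be the channel from $X_v$ to all the other outputs $B_{\sim v}$. It is symmetric because the code is linear. The entropy $H(X^n|B^n)$ is affine in the channel used at each coordinate. It equals $H(X_v|B^n)+H(X^n|X_vB_{\sim v})$, and the second term does not depend on the channel at $v$. Therefore
$$\frac d{ds}h_n(c^{(s)})=\frac1n\mathbb E\sum_{v:\,X_v\not\equiv0}\langle b-a,e_v\rangle ,$$
and each summand lies in $[0,1]$.

Take the depth-$(t+1)$ tree of $v$ using all $d_v$ sockets, and suppose that it is proper. Its tree channel, with the root's own output omitted, is noisier than $e_v$. To obtain it from $e_v$, discard the outputs outside the tree and replace those of the seeds by $|0\rangle$. Then apply $V^\sigma$ for a uniform tree codeword $\sigma$ with root value zero, and forget $\sigma$.

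For a root at position $i$, the ideal mixture of these channels is $(w_i^t)^{\circledast d_v}$. Lemmas 1(2) and 3 give
$$\limsup_n\frac d{ds}h_n(c^{(s)})\le\max_{i\in[1,L]}\big\langle b-a,(w_i^t)^{\circledast d_v}\big\rangle ,$$
where (5) is run with $c^{(s)}$.

Put $\gamma=\sqrt{d_v/\omega}$. We may assume $\gamma<1$, since otherwise part 1 is trivial. For $s\le1-\gamma$, let $t\to\infty$ and apply (13) to $c^{(s)}\preceq c^{(s+\gamma)}$:
$$\limsup_n\frac d{ds}h_n(c^{(s)})\le\frac{\Phi(c^{(s+\gamma)})-\Phi(c^{(s)})}\gamma+\gamma .$$
Integrate over $[0,1-\gamma]$, and bound the derivative by 1 on the remaining interval. The reverse Fatou lemma and monotonicity of $\Phi$ yield
$$\limsup_n\big(h_n(b)-h_n(a)\big)\le\Phi(b)-\Phi(a)+2\gamma.\tag{14}$$

Taking $(a,b)=(\mathsf P,c)$ gives $\limsup h_n(c)\le\Phi(c)+2\gamma$. Next take $(a,b)=(c,\mathsf N)$. The quantity $h_n(\mathsf N)$ is the expected rate, which is at least $R-\omega/\Lambda-o(1)$ by (4). Since $\Phi(\mathsf N)\le R$, we get $\liminf h_n(c)\ge\Phi(c)-2\gamma-\omega/\Lambda$. This proves part 1.

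If a decoder has ensemble-average bit error probability $p$, then data processing, Fano's inequality and concavity give $h_n(c)\le h_2(p)$. Part 3 follows. ∎

### 6.3 Proof of Part 2 of Theorem 2

Let $\pi_\varphi$ be the channel whose outputs are two pure states with overlap $\varphi\in[0,1]$. If $\operatorname{Fid}(a)\ge\varphi>0$, then $\pi_\varphi\preceq a$. Indeed, by Uhlmann's theorem $a_0$ and $a_1$ have purifications with overlap $\operatorname{Fid}(a)$. Tensoring these with a second pure pair lowers the overlap to $\varphi$, and a partial trace recovers $a$.

We claim that $\Gamma(\varphi)=\langle c'-c,\pi_\varphi\rangle$ is positive for all $\varphi>0$. It is nonnegative and nondecreasing by Lemma 1(2). It is continuous, with $\Gamma(1)=H(c')-H(c)>0$.

It is also real-analytic on $(0,1)$. On this interval the two pure states are linearly independent. The average outputs of $c\circledast\pi_\varphi$ and $c'\circledast\pi_\varphi$ therefore have constant rank, and their entries can be chosen analytic in $\varphi$. Their entropies are analytic by a contour integral around the nonzero eigenvalues, and the remaining terms of $\Gamma$ are constant. If $\Gamma$ vanished at some $\varphi_0>0$, it would vanish on $(0,\varphi_0]$, and hence everywhere. This contradicts $\Gamma(1)>0$ and proves the claim.

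Take $\omega>d_v/\Gamma(p_*^2)$. Since $\Phi(c')=0$, inequality (13) shows that for large $t$ and all $i\in[1,L]$,
$$\big\langle c'-c,(w_i^t)^{\circledast d_v}\big\rangle<\Gamma(p_*^2).$$
By the first paragraph and Lemma 1(2), this forces $\operatorname{Fid}(w_i^t)^{d_v}<p_*^2$. Then (1) and (2) give $P_e(x_i^{t+1})\le\operatorname{Fid}(w_i^t)^{d_v-1}<p_*$. ∎

### 6.4 Proof of Theorem 3

Apply Lemma 5 with $y\equiv\mathsf P$. Suppose that $P_e(\zeta^T)>p_*$. For every $t<T$ we have $\zeta^T\preceq\zeta^{t+1}\preceq S_c(\zeta^t)$, so Lemma 2 applies to $a=\zeta^t$. Using (11) at times $t$ and $t+1$, and (10) with $b=\zeta^{t+1}$, we get
$$\frac2\omega\le\frac\epsilon{2d_c}\le\frac{1+D_t-D_{t+2}}\omega+d_vd_c\big(H(\zeta^t)-H(\zeta^{t+1})\big).$$
Summing over $0\le t<T$ gives $T\le2\Lambda+\omega d_vd_c$, a contradiction. Hence $P_e(x_i^T)\le P_e(\zeta^T)\le p_*$ for all $i$. The remaining claims follow from Theorem 1 and (4). ∎

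## 7 Discussion and Future Directions

Spatial coupling closes the gap between local decoding and the optimal measurement, for arbitrary mixed outputs. The main limitation of our result is the size of the constants. For a general channel, we implement the quantum stage by generic circuit synthesis, whose cost can be doubly exponential in $T$. For pure outputs, BPQM [10] provides a structured implementation of that stage. We have not obtained block length and complexity polynomial in $1/\epsilon$, and doing so seems to require a different idea.

Theorem 2 concerns the coupled ensemble. For classical channels, interpolation transfers such formulas to uncoupled ensembles [16]. We do not know whether the necessary convexity holds for quantum channels, so it remains to decide whether $\Phi(c)$ is also the conditional entropy of the uncoupled code.

Finally, Theorem 5 uses entanglement as a catalyst, because its two sets of parity checks need not commute. It would be interesting to reach the same net rate for general states with commuting sparse checks.

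## Appendix A: Proof of Lemma 1

For part 1, send independent uniform bits $X_1,X_2$ through $a,b$, with outputs $A,B$. The chain rule gives
$$H(a)+H(b)=H(X_1+X_2|AB)+H(X_2|AB,X_1+X_2).$$
The first term is $H(a\boxplus b)$. Given $X_1+X_2=s$, applying $V^s$ to $A$ turns the channel from $X_2$ into $a\circledast b$. So the second term is $H(a\circledast b)$.

For part 2, use Stinespring dilations of the two degrading maps. Up to isometries, the outputs of $a$ and $b$ are then $A=A'A''$ and $B=B'B''$, where $A'$ and $B'$ are the outputs of $a'$ and $b'$. Send one uniform bit $X$ through both channels. The outputs are independent given $X$, so
$$H(X|AB)=H(XA)+H(XB)-1-H(AB).$$
The same identity holds with $A'$ in place of $A$, with $B'$ in place of $B$, or with both. In the alternating sum, the terms containing $X$ cancel. This leaves
$$\langle a'-a,b'-b\rangle=H(AB')+H(A'B)-H(AB)-H(A'B')=I(A'';B''|A'B'),$$
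which is nonnegative by strong subadditivity [22].

Adding the nonnegative quantities $\langle a'-a,\mathsf N-b'\rangle$ and $\langle a'-a,b-\mathsf P\rangle$ gives $\langle a'-a,\mathsf N-\mathsf P\rangle=H(a')-H(a)$. This proves the upper bound.

For $\circledast$, part 3 is part 2 applied to the pair $\mathsf P\preceq b$. For $\boxplus$, it then follows from part 1. ∎

## Appendix B: Proof of Lemma 2

Write $k=d_c$ and $\alpha=d_v/d_c$, so that $H(c)\le\alpha-\epsilon$. For a channel $b$, let $I_j(b)=1-H(b^{\boxplus j})$. By (1) and (2), $I_j(b)\le2\delta(b)^j$. Equation (8) becomes
$$kU(b;c)=1-I_k(b)-k\big(I_{k-1}(b)-I_k(b)\big)-\frac1\alpha H\big(c\circledast g(b)^{\circledast d_v}\big).\tag{15}$$

**Case 1: $H(S_c(a))\ge\alpha/4$.** Let $b=S_c(a)$. By (1), $\delta(b)\le\vartheta:=1-2h_2^{-1}(\alpha_0/4)<1$. The last entropy in (15) is at most $H(c)$, so
$$kU(b;c)\ge1-kI_{k-1}(b)-H(c)/\alpha\ge\epsilon-2k\vartheta^{k-1}.$$
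This is at least $\epsilon/2$ when $k\ge C\log(2/\epsilon)$ and $C=C(\alpha_0)$ is large enough.

**Case 2: $H(S_c(a))<\alpha/4$.** Take $b=a$, and write $I_j=I_j(a)$. The last entropy in (15) is at most $H(S_c(a))$, so that term subtracts at most $1/4$.

By Lemma 1(1), $I_{m-1}-I_m=H(a)-\langle a,a^{\boxplus(m-1)}\rangle$. These differences are nonnegative and nonincreasing in $m$. With $j=\lfloor k/2\rfloor$, it follows that $I_j-I_k\ge\frac k2(I_{k-1}-I_k)$. Hence
$$I_k+k(I_{k-1}-I_k)\le2I_j\le4\delta(a)^{(k-1)/2}.\tag{16}$$

On the other hand, the hypothesis on $a$, together with (1) and (2), gives
$$p_*<P_e(S_c(a))\le\operatorname{Fid}(g(a))^{d_v-1}\le\exp\Big(-\tfrac12(d_v-1)\,\delta(a)^{2(k-1)}\Big).$$
The right side of (16) is therefore at most $4\big(2\ln(64k^4)/(\alpha_0k-1)\big)^{1/4}$. This is at most $1/4$ when $C$ is large enough. Thus $kU(a;c)\ge1/2\ge\epsilon/2$. ∎

## References

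[1] N. Tan, P. Pascual Cobo and R. Venkataramanan, "Quantitative group testing and pooled data in the linear regime with sublinear tests," arXiv:2408.00385, 2024.

[2] A. S. Holevo, "The capacity of the quantum channel with general signal states," *IEEE Trans. Inf. Theory*, 1998; B. Schumacher and M. D. Westmoreland, "Sending classical information via noisy quantum channels," *Phys. Rev. A*, 1997.

[3] S. Kudekar, T. Richardson and R. Urbanke, "Spatially coupled ensembles universally achieve capacity under belief propagation," *IEEE Trans. Inf. Theory*, 2013.

[4] S. Kumar, A. J. Young, N. Macris and H. D. Pfister, "Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels," *IEEE Trans. Inf. Theory*, 2014.

[5] A. Yedla, Y.-Y. Jian, P. S. Nguyen and H. D. Pfister, "A simple proof of Maxwell saturation for coupled scalar recursions," *IEEE Trans. Inf. Theory*, 2014.

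[6] M. M. Wilde and S. Guha, "Polar codes for classical-quantum channels," *IEEE Trans. Inf. Theory*, 2013.

[7] M. M. Wilde, O. Landon-Cardinal and P. Hayden, "Towards efficient decoding of classical-quantum polar codes," *Proc. TQC*, 2013.

[8] J. M. Renes, "Belief propagation decoding of quantum channels by passing quantum messages," *New J. Phys.*, 2017.

[9] N. Rengaswamy, K. P. Seshadreesan, S. Guha and H. D. Pfister, "Belief propagation with quantum messages for quantum-enhanced classical communications," *npj Quantum Inf.*, 2021.

[10] C. Piveteau and J. M. Renes, "Quantum message-passing algorithm for optimal and efficient decoding," *Quantum*, 2022.

[11] C. Piveteau and J. M. Renes, "Efficient and optimal quantum state discrimination via quantum belief propagation," preprint, 2025.

[12] S. Brandsen, A. Mandal and H. D. Pfister, "Belief propagation with quantum messages for symmetric classical-quantum channels," *Proc. IEEE ITW*, 2022.

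[13] G. D. Forney, *Concatenated Codes*, MIT Press, 1966.

[14] A. Jiménez Felström and K. S. Zigangirov, "Time-varying periodic convolutional codes with low-density parity-check matrix," *IEEE Trans. Inf. Theory*, 1999.

[15] S. Kudekar, T. Richardson and R. Urbanke, "Wave-like solutions of general 1-D spatially coupled systems," *IEEE Trans. Inf. Theory*, 2015.

[16] A. Giurgiu, N. Macris and R. Urbanke, "Spatial coupling as a proof technique and three applications," *IEEE Trans. Inf. Theory*, 2016.

[17] J. Barbier, M. Dia, N. Macris, F. Krzakala, T. Lesieur and L. Zdeborová, "Mutual information for symmetric rank-one matrix estimation: A proof of the replica formula," *Proc. NIPS*, 2016.

[18] C. Méasson, A. Montanari, T. Richardson and R. Urbanke, "The generalized area theorem and some of its consequences," *IEEE Trans. Inf. Theory*, 2009.

[19] I. Sason and R. Urbanke, "Parity-check density versus performance of binary linear block codes over memoryless symmetric channels," *IEEE Trans. Inf. Theory*, 2003.

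[20] K. Kasai, "Spatially coupled MacKay–Neal codes achieve capacity on BMS channels at fixed degrees," arXiv:2609.15526, 2026.

[21] J. M. Renes, "Duality of channels and codes," *IEEE Trans. Inf. Theory*, 2018; C. Hirche and D. Reeb, "Bounds on information combining with quantum side information," *IEEE Trans. Inf. Theory*, 2018.

[22] E. H. Lieb and M. B. Ruskai, "Proof of the strong subadditivity of quantum-mechanical entropy," *J. Math. Phys.*, 1973.

[23] R. König, R. Renner and C. Schaffner, "The operational meaning of min- and max-entropy," *IEEE Trans. Inf. Theory*, 2009; M. Tomamichel, *Quantum Information Processing with Finite Resources*, Springer, 2016.

[24] C. A. Fuchs and J. van de Graaf, "Cryptographic distinguishability measures for quantum-mechanical states," *IEEE Trans. Inf. Theory*, 1999.

[25] J. Gao, "Quantum union bounds for sequential projective measurements," *Phys. Rev. A*, 2015.

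[26] S. Arora, C. Daskalakis and D. Steurer, "Message-passing algorithms and improved LP decoding," *IEEE Trans. Inf. Theory*, 2012.

[27] I. Devetak and A. Winter, "Classical data compression with quantum side information," *Phys. Rev. A*, 2003.

[28] M. Horodecki, J. Oppenheim and A. Winter, "Quantum state merging and negative information," *Commun. Math. Phys.*, 2007.

[29] J.-C. Boileau and J. M. Renes, "Optimal state merging without decoupling," *Proc. TQC*, 2009.

[30] R. G. Gallager, *Information Theory and Reliable Communication*, Wiley, 1968; H. Imai and S. Hirakawa, "A new multilevel coding method using error-correcting codes," *IEEE Trans. Inf. Theory*, 1977.
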